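\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hf}{\mathcal H^f}

\begin{document}

\title{A 0-1 Law for Every Dense Lattice Orbit in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $x=(\theta,1)$, where $\theta$ is irrational with convergents $p_k/q_k$, and let $\psi$ be positive and non-increasing. We prove that $|\gamma x-y|<\psi(\|\gamma\|)$ has infinitely many solutions $\gamma\in\SL_2(\Z)$ for almost all or for almost no $y\in\R^2$, according as
\[
\sum_{k}\ \sum_{q_k^2\le n<q_{k+1}^2}\psi(n)\min\Big(\psi(n),\frac{q_k}{q_{k+1}}+\frac{n}{q_{k+1}^2}\Big)
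\]
diverges or converges. This is a case of a criterion that holds for every dense orbit of every lattice in $\SL_2(\R)$ or $\SL_2(\C)$, and hence for every non-closed horocycle on a hyperbolic surface of finite area. We determine the orbits for which the volume series alone decides, and we find the best rate that is valid for all dense orbits. We also give a necessary and sufficient condition for Hausdorff measures.
\end{abstract}

\maketitle

\section{Introduction and Results}

We study the inequality
\begin{equation}\label{ineq}
|\gamma x-y|<\psi(\|\gamma\|),
\end{equation}
to be solved in elements $\gamma$ of a lattice $\Gamma$ in $G=\SL_2(F)$, where $F$ is $\R$ or $\C$. Here $x,y\in F^2$ are column vectors, $|\cdot|$ is the Euclidean norm and $\|\cdot\|$ is the operator norm. The letter $\psi$ always denotes a positive, non-increasing function on $(0,\infty)$. We fix $x$ and write $W(\psi)$ for the set of $y$ for which (\ref{ineq}) has infinitely many solutions.

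For $\Gamma=\SL_2(\Z)$ and $x=(\theta,1)$, we are asking that $a\theta+b-y_1$ and $a'\theta+b'-y_2$ be small, subject to $ab'-a'b=1$. The metric theory of a single such inequality, with $\theta$ fixed, is complete. Kurzweil \cite{Ku} proved a 0-1 law, and he showed that $\sum\psi(n)$ decides the alternative for all $\psi$ precisely when $\theta$ is badly approximable. Fuchs and Kim found the series that decides it for arbitrary $\theta$.

\begin{theorem}[Fuchs and Kim \cite{FK}]\label{thm-FK}
Let $p_k/q_k$ be the convergents of an irrational $\theta$. The inequality $|n\theta-m-s|<\psi(n)$ has infinitely many solutions $(n,m)\in\mathbb N\times\Z$ for almost all $s$ if and only if
\[
\sum_{k\ge0}\ \sum_{q_k\le n<q_{k+1}}\min(\psi(n),|q_k\theta-p_k|)=\infty.
\]
\end{theorem}

Kim and Neckrasov \cite{KN} recently obtained a criterion for every fixed system of linear forms, under a regularity assumption on $\psi$. In these results the group that acts is abelian.

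Less is known about (\ref{ineq}). The limit distribution of dense orbits was found by Ledrappier \cite{Le} and Nogueira \cite{No}. Maucourant and Weiss \cite{MW} made it effective, which gives solutions when $\psi(t)=t^{-\alpha}$ and $\alpha$ is small. For $\SL_2(\Z)$, Laurent and Nogueira \cite{LN1} proved that the critical value of $\alpha$ for almost all $y$ lies between $1/3$ and $1/2$. In \cite{LN2} they conjectured that it is $1/2$ for every dense orbit of every lattice in $\SL_2(\R)$, or at least for almost every orbit. Ghosh, Gorodnik and Nevo \cite{GGN} and Kelmer \cite{Ke} bounded the exponent for almost all $x$, and Pollicott \cite{Po} and Singhal \cite{Si} treated complex lattices. We know of no published lower bound beyond $1/3$ in the real case.

We give a necessary and sufficient condition for all dense orbits and all $\psi$. For the modular group it has the following form.

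\begin{theorem}\label{thm-mod}
Let $\Gamma=\SL_2(\Z)$ and $x=(\theta,1)$, where $\theta$ is irrational with convergents $p_k/q_k$. Then $W(\psi)$ has full Lebesgue measure if
\begin{equation}\label{series-mod}
\sum_{k\ge0}\ \sum_{q_k^2\le n<q_{k+1}^2}\psi(n)\min\Big(\psi(n),\frac{q_k}{q_{k+1}}+\frac{n}{q_{k+1}^2}\Big)
\end{equation}
diverges, and measure zero if it converges.
\end{theorem}

For a general lattice, cusps take the place of rational numbers. Put $d=\dim_\R F$ and $v\wedge w=\det(v,w)$. A line in $F^2$ is \emph{cuspidal} if a non-trivial unipotent element of $\Gamma$ fixes it. These lines form finitely many $\Gamma$-orbits. Choose one line in each orbit and a non-zero vector on it, and let $V$ be the union of the $\Gamma$-orbits of these vectors. We take the vectors so long that
\begin{equation}\label{wedge}
|v\wedge w|\ge1\qquad\text{for non-proportional } v,w\in V,
\end{equation}
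which amounts to choosing disjoint cusp neighbourhoods. For $\SL_2(\Z)$ we take the primitive integer vectors, and for cocompact $\Gamma$ the set $V$ is empty.

We call $x\neq0$ \emph{irrational} if it lies on no cuspidal line. These are the vectors with dense orbit. For such $x$ put
\[
\delta(t)=\min\Big(\{1\}\cup\big\{|x\wedge v|\,(|v|+t|x\wedge v|):\ v\in V,\ |v|^2\le t\big\}\Big).
\]

\begin{theorem}\label{main}
Let $\Gamma$ be a lattice in $\SL_2(F)$ and let $x$ be irrational. Then $W(\psi)$ has full Lebesgue measure if
\begin{equation}\label{series}
\sum_{n\ge1}n^{d-1}\Big(\psi(n)\min\big(\psi(n),\delta(n)\big)\Big)^d
\end{equation}
diverges, and measure zero if it converges.
\end{theorem}

The theorem also settles the shrinking target problem, with almost every centre, along each non-closed horocycle. We describe three further consequences in the case of $\SL_2(\Z)$.
\begin{itemize}
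\item The volume series $\sum\psi(n)^2$ decides the measure of $W(\psi)$ for all $\psi$ if and only if $\inf_{q\ge1,\,p}q^2|q\theta-p|>0$. Unlike Kurzweil's condition, this holds for almost all $\theta$ and, by Roth's theorem, for all algebraic irrationals.
\item For every irrational $\theta$ and almost all $y$,
\[
\liminf_{\|\gamma\|\to\infty}\sqrt{\|\gamma\|\log\|\gamma\|}\;|\gamma x-y|=0,
\]
and no faster rate holds for all $\theta$. The displayed statement holds for every dense orbit of every lattice in $\SL_2(\R)$, which gives the exponent conjectured in \cite{LN2}.
\item There is a necessary and sufficient condition for $W(\psi)$ to have full Hausdorff $f$-measure, again with no hypothesis on $\theta$ and no regularity of $\psi$.
\end{itemize}

The proof is a second moment argument that uses no rate of mixing. Two nearby orbit points $\gamma x,\gamma'x$ give an element $\gamma^{-1}\gamma'$ in a ball of $G$, where lattice points are easy to count. This element determines the pair up to boundedly many choices, unless the two points are nearly proportional. We exclude such pairs by deleting a radial strip from each target. The remaining clusters come from the cusps, and $\delta$ is the spacing within a cluster.

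Section \ref{sec-proof} contains the proofs of Theorems \ref{main} and \ref{thm-mod} and the statement for horocycles. Section \ref{sec-KT} gives the counterparts of the theorems of Kurzweil and Tseng, and Section \ref{sec-rate} gives the universal rate. Hausdorff measures are treated in Section \ref{sec-H}.

\section{Proof of the Main Theorem}\label{sec-proof}

Lebesgue measure on $F^2$ is denoted by $\mu$. An \emph{annulus} is a set $K=\{y:b^{-1}\le|y|\le b\}$. The letters $S,T,T'$ denote powers of two that are at least $1$, and sums over them run through such powers. Implied constants may depend on $\Gamma$, $V$, $x$ and an annulus $K$, but not on $\psi$.

For $v\in F^2$ and $j\in F$ let $P_{v,j}\in G$ be the map $y\mapsto y+j(v\wedge y)v$. Besides (\ref{wedge}), we use two standard facts about cusps; see \cite[Ch.~2]{Iw} and \cite[Ch.~2]{EGM}.
\begin{itemize}
\item[(C1)] The stabilizer of $v\in V$ in $\Gamma$ is $\{P_{v,j}:j\in\Lambda_v\}$, where $\Lambda_v$ is a lattice in $F$ that depends only on $\Gamma v$. It has finite index in the stabilizer $\Gamma_v$ of the line $Fv$, and $\Gamma_v$ multiplies $v$ by roots of unity.
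\item[(C2)] For $\varepsilon>0$, the set of $\Gamma g$ with $|g^{-1}v|\ge\varepsilon$ for all $v\in V$ is compact.
\end{itemize}
By (\ref{wedge}), we have $|v|\gg1$ on $V$. Moreover, uniformly in $h\in G$,
\begin{equation}\label{count-V}
\#\{w\in hV:|w|\le X\}\ll1+X^{2d},
\end{equation}
because the lines through these vectors are $X^{-2}$-separated in $\mathbb P^1(F)$, and each line carries boundedly many of them.

Fix $g_0\in G$ with first column $x$. For $v\in V$ write $g_0^{-1}v=(\xi_v,\eta_v)$, so that $\eta_v=x\wedge v\ne0$. Put $\kappa=|x|/3$ and
\[
I_v=\big[\,|v|^2,\ \kappa^2|\eta_v|^{-2}\,\big].
\]
We call $v$ a \emph{convergent} if $I_v\neq\emptyset$, and we keep one convergent on each such line. We call $T$ \emph{thin} if it lies in some $I_v$, and \emph{thick} otherwise. For $T\in I_v$ set
\[
H(T)=|v|+T|\eta_v|,\qquad \ell(T)=T|\eta_v|/|v|.
\]
Let $T_v$ be the power of two in $[|v|^2/2,|v|^2)$. Finitely many convergents, and finitely many $T$, can always be ignored. Finally, let $h_T=g_0\,\mathrm{diag}(T^{1/2},T^{-1/2})$.

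\begin{lemma}\label{times}
\begin{enumerate}
\item[(i)] The intervals $I_v$ are disjoint. The numbers $T_v$ are thick and distinct, and there are infinitely many thick $T$.
\item[(ii)] If $T$ is thick, then $\delta(T)\asymp1$. If $T\in I_v$, then $|\eta_v|H(T)\ll\delta(T)\le|\eta_v|H(T)$.
\item[(iii)] If $T\in I_v$, then $|h_T^{-1}v|\asymp H(T)/\sqrt T\ll1$. If $w\in V$ and $T\notin I_w$, then $|h_T^{-1}w|\gg1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v,w$ be distinct convergents with $|w|\le|v|$. From $(v\wedge w)x=\eta_wv-\eta_vw$ we get
\[
3\kappa\le|\eta_w||v|+|\eta_v||w|\le|\eta_w||v|+\kappa .
\]
Hence $\max I_w\le|v|^2/4$. As each $I_v$ is bounded, (i) follows.

If $|w|^2\le T$ and $T\notin I_w$, then $T|\eta_w|^2>\kappa^2$. If $T\in I_v$, then $|\eta_v|H(T)\le\kappa+\kappa^2$. This gives (ii). Part (iii) follows from $|h_T^{-1}w|\asymp(|w|+T|\eta_w|)/\sqrt T$.
\end{proof}

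By a \emph{dimension function} we mean a continuous, non-decreasing $f:(0,\infty)\to(0,\infty)$ with $f(0+)=0$ for which $r^{-2d}f(r)$ is non-increasing. The corresponding Hausdorff measure is $\Hf$. Put
\[
\Phi_f(T,r)=T^df(r)\min\big(1,\delta(T)/r\big)^d,\qquad \Phi(T,r)=\big(Tr\min(r,\delta(T))\big)^d,
\]
so that $\Phi=\Phi_f$ for $f(r)=r^{2d}$. The function $\delta(t)/t$ is non-increasing. Hence, by condensation, (\ref{series}) converges if and only if $\sum_T\Phi(T,\psi(T))$ does. For the same reason,
\begin{equation}\label{scale}
\Phi_f(2T,r)\le4^d\Phi_f(T,r).
\end{equation}
In particular, replacing $\psi(t)$ by $c\psi(c't)$ does not affect the convergence of (\ref{series}). For $r\le1$, Lemma \ref{times}(ii) and summation of geometric series give
\begin{equation}\label{geom}
\begin{aligned}
\sum_{T\le S}\Phi_f(T,r)&\ll S^df(r)\asymp\Phi_f(S,r)&&\text{if $S$ is thick},\\
\sum_{T_v<T\le S}\Phi_f(T,r)&\ll\Phi_f(S,r)&&\text{if }S\in I_v.
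\end{aligned}
\end{equation}

We shall also use the identities
\begin{equation}\label{row}
\gamma v=\xi_v\,\gamma x+\eta_v\,\gamma g_0e_2,\qquad
\gamma P_{v,j}x=\gamma x-j\eta_v\,\gamma v,
\end{equation}
where $e_2=(0,1)$. The second one shows that the orbit is arranged in rows. For $\SL_2(\Z)$ these rows underlie the construction in \cite{LN1}.

\subsection{Proof of the Convergence Part.} We treat all Hausdorff measures at once.

\begin{lemma}\label{conv}
If $\sum_T\Phi_f(T,\psi(T))<\infty$, then $\Hf(W(\psi))=0$.
\end{lemma}

\begin{proof}
The terms with $T$ thick show that $\psi\to0$. Fix an annulus $K$, let $T$ be large, and put $r=\psi(T)\le1$. Let $E_T$ be the union of the balls $B(\gamma x,r)$ with $\gamma x\in K$ and $\|\gamma\|\le2T$. It suffices to show that $\Hf(\limsup E_T)=0$.

There are $O(T^d)$ such $\gamma$, by (\ref{upper}) below. For thick $T$ this gives a cover of $E_T$ whose $f$-sum is $O(\Phi_f(T,r))$.

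Let $T\in I_v$. We have $|\xi_v|\asymp|v|$, since $|\eta_v|\le\kappa/|v|$. By (\ref{row}), the vector $w=\gamma v$ has length $O(H(T))$, so it takes $O(H(T)^{2d})$ values by (\ref{count-V}). By (C1) and (\ref{row}), the points $\gamma x$ with a given $w$ lie on one affine $F$-line, within $O(\ell(T))$ of $w/\xi_v$.

If $r\le\ell(T)$, then $E_T$ is therefore covered by
\[
\ll H(T)^{2d}\big(\min(1,\ell(T))/r\big)^d\asymp\big(T\delta(T)/r\big)^d
\]
balls of radius $O(r)$. The better of our two covers has $f$-sum $O(\Phi_f(T,r))$.

If $r>\ell(T)$, then $H(T)\le2|v|$, and $E_T$ lies in the union of the balls of radius $O(\psi(T_v))$ about the points $w/\xi_v$ with $w\in V$ and $|w|\ll|v|$. This cover does not depend on $T$. It serves for all such $T\in I_v$ together, and its $f$-sum is $\ll|v|^{2d}f(\psi(T_v))\asymp\Phi_f(T_v,\psi(T_v))$.

The total $f$-sum is finite, so the Borel--Cantelli lemma for $\Hf$ applies.
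\end{proof}

\subsection{Proof of the Divergence Part.} For $z=(z_1,z_2)\ne0$ and $t\in F$ let
\[
\sigma(z)=\begin{pmatrix}z_1&-\bar z_2/|z|^2\\ z_2&\bar z_1/|z|^2\end{pmatrix},\qquad
u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix}.
\]
Define $t(\gamma)\in F$ by $\gamma g_0=\sigma(\gamma x)u_{t(\gamma)}$. If $\gamma x$ lies in an annulus $K$, then $\|\gamma\|\asymp1+|t(\gamma)|$. If also $\gamma'x\in K$ and $|t(\gamma)-t(\gamma')|\le1$, then $\gamma'\gamma^{-1}$ lies in a fixed compact set. Since $\Gamma$ is discrete, we obtain, uniformly in $t_0$,
\begin{equation}\label{upper}
\#\{\gamma:\gamma x\in K,\ |t(\gamma)-t_0|\le X\}\ll(1+X)^d.
\end{equation}

The first lemma provides many orbit points. Its proof begins with a simple case of the non-divergence argument of Margulis and Dani; see \cite{Da}.

\begin{lemma}\label{many}
There is an annulus $K$ such that, for all large $T$, there is a set $\Gamma(T)\subset\Gamma$ with $\#\Gamma(T)\asymp T^d$ whose elements satisfy $\gamma x\in K$, $|t(\gamma)|\le T$ and, if $T\in I_v$, also $|\gamma v|\gg H(T)$.
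\end{lemma}

\begin{proof}
Let $0<\varepsilon\le1/4$ and $B=\{s\in F:|s|\le T/2\}$. For $w\in V$ we have $(g_0u_{-s})^{-1}w=(\xi_w+s\eta_w,\eta_w)$. For those $w$ with $|\eta_w|<\varepsilon$, consider the concentric balls
\[
\Delta_w(a)=\{s\in F:|\xi_w+s\eta_w|<a\}.
\]
By (\ref{wedge}), the balls $\Delta_w(1/2)$ that belong to different lines are disjoint. At most one of them contains $0$, so none contains $B$ when $T$ is large. Consequently, if $\Delta_w(\varepsilon)$ meets $B$, then $\Delta_w(1/2)$ has radius at most $2T$ and lies in $\{|s|\le5T\}$. The balls $\Delta_w(\varepsilon)$ thus cover a proportion $O(\varepsilon^d)$ of $B$. Fix $\varepsilon$ so that this proportion is at most $1/2$.

For each remaining $s\in B$, (C2) gives a $\gamma$ for which $\gamma g_0u_{-s}=\sigma(\gamma x)u_{t(\gamma)-s}$ lies in a fixed compact set. Then $\gamma x$ lies in a fixed annulus $K$, and $|t(\gamma)-s|\ll1$. Hence $\gg T^d$ elements satisfy $\gamma x\in K$ and $|t(\gamma)|\le T$.

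Suppose that $T\in I_v$ and that one of these elements has $|\gamma v|\le\varepsilon_1H(T)$. Then $|\xi_v+t(\gamma)\eta_v|\ll\varepsilon_1H(T)$, and so
\[
H(T)\asymp|\xi_v|+T|\eta_v|\ll\varepsilon_1H(T)+T|\eta_v|.
\]
For small $\varepsilon_1$ this gives $H(T)\ll T|\eta_v|$, and $t(\gamma)$ is within $O(\varepsilon_1T)$ of $-\xi_v/\eta_v$. By (\ref{upper}), a small fixed $\varepsilon_1$ allows us to discard all such elements.
\end{proof}

The next lemma is a form of the classical bound for lattice points in a hyperbolic ball; compare \cite[Ch.~2]{Iw}. Given $T$ and $T'$, call $g\in\Gamma$ \emph{special} if $T\in I_v$, $T'\in I_{v'}$ and $gv'\in Fv$. There are no special elements if $T$ or $T'$ is thick.

\begin{lemma}\label{count}
Let $R\ge1$. Among the $g\in\Gamma$ with $\|h_T^{-1}gh_{T'}\|\le R$, the number of non-special ones is $O(R^{2d})$, and the number of special ones is
\[
\ll\bigg(\frac{R\sqrt{TT'}}{H(T)H(T')}\bigg)^d.
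\]
\end{lemma}

\begin{proof}
Suppose that $T'$ is thick. By Lemma \ref{times}(iii) and (C2), there is a fixed bounded neighbourhood $O$ of the identity such that the sets $h_T^{-1}gh_{T'}O$, $g\in\Gamma$, are disjoint. For the $g$ in question, they consist of matrices of norm $O(R)$, and these matrices have Haar measure $O(R^{2d})$. If $T$ is thick, we pass to inverses.

Now let $T\in I_v$ and $T'\in I_{v'}$. Put $\lambda=|h_T^{-1}v|$, $\lambda'=|h_{T'}^{-1}v'|$ and $w=h_T^{-1}gv'$. Then $|w|\le R\lambda'$. The elements with the same $w$ are the $gP_{v',j}$ with $j\in\Lambda_{v'}$, and
\[
\|h_T^{-1}gP_{v',j}h_{T'}-h_T^{-1}gh_{T'}\|=|j||w|\lambda'.
\]
Since $|w|\lambda'\le R\lambda'^2\ll R$, each $w$ accounts for $O\big((R/(|w|\lambda'))^d\big)$ elements.

Special elements give $O(1)$ vectors $w$, all of length $\lambda$. With Lemma \ref{times}(iii), this proves the second bound. The other elements have $|w|\gg1$. By (\ref{count-V}), those with $|w|\asymp X$ number $O(X^d(R/\lambda')^d)$. Summing over dyadic $X\ll R\lambda'$ gives $O(R^{2d})$.
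\end{proof}

Put $e(T,T')=(T|\eta_v|/H(T'))^d$ if $T\in I_v$ and $T'$ is thin, and $e(T,T')=0$ otherwise. Then
\begin{equation}\label{sum-e}
\sum_{T\le T'}e(T,T')\ll1.
\end{equation}
Indeed, let $T'\in I_{v'}$. For $T<|v'|^2$ use $T|\eta_v|\le\kappa\sqrt T$ and $H(T')\ge|v'|$. For the other $T$ we have $v=v'$, and so $e(T,T')\le(T/T')^d$.

\begin{lemma}\label{pairs}
Let $T\le T'$ be large and let $1/T\le r\le1$. Consider the pairs $(\gamma,\gamma')\in\Gamma(T)\times\Gamma(T')$ with $|\gamma x-\gamma'x|\le2r$.
\begin{enumerate}
\item[(i)] The number of pairs with $|\gamma x\wedge\gamma'x|\ge r|\gamma x|/4$ is
\[
\ll(TT'r^2)^d+\big(T'r/\delta(T)\big)^de(T,T').
\]
\item[(ii)] If $T=T'$, the number of all pairs is $\ll(Tr)^{2d}+T^d\max(1,r/\delta(T))^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $g=\gamma^{-1}\gamma'$, $t=t(\gamma)$ and $t'=t(\gamma')$. Since $\sigma$ is Lipschitz on $K$,
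\[
\sigma(\gamma x)^{-1}\sigma(\gamma'x)=\begin{pmatrix}a&b\\c&a'\end{pmatrix}=I+O(r).
\]
The entry $c=\gamma x\wedge\gamma'x=x\wedge gx$ depends only on $g$. Multiplying by $u_{-t}$ on the left and by $u_{t'}$ on the right gives
\[
g_0^{-1}gg_0=\begin{pmatrix}a-tc&t'(a-tc)+b-ta'\\ c&a'+t'c\end{pmatrix}.
\]
We draw two conclusions. First, estimating the four entries,
\begin{equation}\label{ball}
\|h_T^{-1}gh_{T'}\|\ll(|c|+1/T)\sqrt{TT'}.
\end{equation}
Second, the upper left entry is $1-tc+O(r)$. So $g$ confines $t$ to a ball of radius $O(r/|c|)$. As $|c|\ll r$, the bound (\ref{upper}) shows that
\begin{equation}\label{fibre}
\text{each $g$ arises from $O\big(\min(T,r/|c|)^d\big)$ pairs.}
\end{equation}

In (i) we have $|c|\asymp r$, so each $g$ arises from $O(1)$ pairs. Apply Lemma \ref{count} with $R\asymp r\sqrt{TT'}$, and use $\delta(T)\le|\eta_v|H(T)$ for the special elements.

For (ii), consider first the non-special $g$. By (\ref{ball}), (\ref{fibre}) and Lemma \ref{count}, those with $|c|\le1/T$ give $O(T^d)$ pairs. Those with $|c|\asymp X$, where $1/T\le X\ll r$, give $O((XT)^{2d}(r/X)^d)$ pairs. The sum over dyadic $X$ is $O((Tr)^{2d})$.

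A special $g$ lies in $\Gamma_v$, so $g=g_1P_{v,j}$ with $g_1$ among $O(1)$ coset representatives. For fixed $\gamma$ and $g_1$, the points $\gamma gx$ lie on an affine $F$-line. By (\ref{row}) and Lemma \ref{many}, their mutual distances are $\gg|\eta_v||\gamma v|\gg\delta(T)$. Hence each $\gamma$ has $O(\max(1,r/\delta(T))^d)$ such partners.
\end{proof}

Assume now that $\sum_T\Phi(T,\psi(T))=\infty$. If $\psi$ does not tend to zero, we replace it by $\min(\psi(t),t^{-1/2})$. The terms with $T$ thick show that the series still diverges.

\begin{lemma}\label{select}
There are powers of two $S_1<S_2<\cdots$ and radii $r_j$ such that
\[
1/S_j\le r_j\le\min(1,\psi(S_j)),\qquad r_{j+1}\le r_j/4,\qquad \sum_j\Phi(S_j,r_j)=\infty.
\]
\end{lemma}

\begin{proof}
For $i\ge1$ let $\mathcal T_i=\{T:2^{-i}\le\psi(T)<2^{1-i}\}$. This is a finite run of consecutive powers of two. If it is non-empty, we claim that
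\[
\sum_{T\in\mathcal T_i}\Phi(T,2^{-i})\ll\max_{T\in\mathcal T_i}\Phi(T,2^{-i}).
\]
Let $S=\max\mathcal T_i$. If $S$ is thick, use the first line of (\ref{geom}). If $S\in I_v$, the second line handles the terms with $T>T_v$. If there are further terms, then $T_v\in\mathcal T_i$, and the first line handles them.

For each such $i$, pair a maximizing $T$ with $r=2^{-i}$. The sum of $\Phi$ over these pairs diverges. The pairs with $r<1/T$ contribute at most $\sum T^{-d}$, and we discard them. Finally, we restrict $i$ to a suitable parity.
\end{proof}

We can now finish the proof of Theorem \ref{main}. For $z\ne0$ put
\[
D(z,r)=\{y\in B(z,r):|z\wedge y|\ge r|z|/2\}.
\]
This set does not contain $z$, and its measure is a constant times $r^{2d}$. If it meets $B(z',r')$ with $r'\le r/4$, then $|z-z'|\le2r$ and $|z\wedge z'|\ge r|z|/4$.

As in \cite{FK,KN}, we discount each point by the size of its cluster. For large $j$ let
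\[
\chi_j=\min\big(1,\delta(S_j)/r_j\big)^d\sum_{\gamma\in\Gamma(S_j)}1_{D(\gamma x,r_j)},\qquad\Phi_j=\Phi(S_j,r_j).
\]
Lemmas \ref{many} and \ref{pairs} give, for $i<j$,
\[
\int\chi_j\,d\mu\asymp\Phi_j,\qquad
\int\chi_j^2\,d\mu\ll\Phi_j^2+\Phi_j,\qquad
\int\chi_i\chi_j\,d\mu\ll\Phi_i\Phi_j+\Phi_j\,e(S_i,S_j).
\]
Let $\chi=\sum_{M\le j\le N}\chi_j$ and $\Sigma=\sum_{M\le j\le N}\Phi_j$. By (\ref{sum-e}) and the Cauchy--Schwarz inequality,
\[
\mu(\chi>0)\ge\frac{(\int\chi\,d\mu)^2}{\int\chi^2\,d\mu}\gg\frac{\Sigma^2}{\Sigma^2+\Sigma}.
\]
All the $\chi_j$ vanish outside the $1$-neighbourhood $K^+$ of $K$. Let $N\to\infty$ and then $M\to\infty$. We find that the points at which infinitely many $\chi_j$ are positive form a set of measure at least $c_0>0$.

Choose a power of two $C_0$ with $\|\gamma\|\le C_0T$ on $\Gamma(T)$. If $\chi_j(y)>0$, then some $\gamma$ satisfies
\[
0<|\gamma x-y|<r_j\le\psi(\|\gamma\|/C_0).
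\]
Since $r_j\to0$, infinitely many $j$ give infinitely many $\gamma$. Therefore
\begin{equation}\label{positive}
\mu\big(K^+\cap W(\psi(\cdot/C_0))\big)\ge c_0,
\end{equation}
where $c_0$, $C_0$ and $K^+$ do not depend on $\psi$.

We pass to full measure by ergodicity, as in \cite{Su}. Let $\psi_n(t)=\psi(nt)/n$. By (\ref{scale}), we may apply (\ref{positive}) to $\psi_n(C_0t)$, and we get $\mu(K^+\cap W(\psi_n))\ge c_0$. The sets $W(\psi_n)$ decrease, so their intersection has positive measure. This intersection is $\Gamma$-invariant, because $\gamma W(\psi_{nm})\subset W(\psi_n)$ for $m\ge\|\gamma\|$. By Moore's theorem \cite{Mo}, the group $\{u_t\}$ is ergodic on $\Gamma\backslash G$. Equivalently, $\Gamma$ is ergodic on $F^2$. So the intersection has full measure, and so has $W(\psi)$.\qed

\subsection{Continued Fractions and Horocycles.}

\begin{proof}[Proof of Theorem \ref{thm-mod}]
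For $q_k^2\le n<q_{k+1}^2$ with $k$ large, put $\delta^*(n)=q_k/q_{k+1}+n/q_{k+1}^2\le2$. Let $v=(p,q)$ be primitive with $|v|^2\le n$. We use the best approximation property of the convergents. If $|q|\ge q_k$, then $|\eta_v|\ge1/(2q_{k+1})$, and so $|\eta_v|(|v|+n|\eta_v|)\ge\delta^*(n)/4$. If $|q|<q_k$, then $|\eta_v|\ge1/(2q_k)$, and so $n|\eta_v|^2\ge1/4$. Thus $\delta(n)\gg\delta^*(n)$.

In the other direction, choose an integer $C$ with $p_k^2+q_k^2\le Cq_k^2$ for all $k$. The vector $(p_k,q_k)$ shows that $\delta(m)\ll\delta^*(n)$ for $Cn\le m<C(n+1)$. For these $m$ we also have $\psi(m)\le\psi(n)$. Hence (\ref{series-mod}) and (\ref{series}) converge together.
\end{proof}

Give $\Gamma\backslash G$ the distance induced by a left-invariant Riemannian metric on $G$. The orbit $\{\Gamma g_0u_s:s\in F\}$ is non-compact exactly when the first column $x$ of $g_0$ is irrational.

\begin{corollary}
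Suppose that this orbit is not compact. The set of $z\in\Gamma\backslash G$ such that $\operatorname{dist}(\Gamma g_0u_s,z)<\psi(|s|)$ for an unbounded set of $s\in F$ has full or zero Haar measure, according as (\ref{series}) diverges or converges.
\end{corollary}

\begin{proof}
As before, we may assume that $\psi\to0$. Fix $g=\sigma(y)u_t$. If $\gamma g_0u_s$ is within a small distance $r$ of $g$, then $|\gamma x-y|\ll_g r$. Conversely, if $|\gamma x-y|<r$ and $s=t-t(\gamma)$, then $\gamma g_0u_s=\sigma(\gamma x)u_t$ is within $O_g(r)$ of $g$. In both cases $\|\gamma\|\asymp_g1+|s|$. Now apply Theorem \ref{main} to the functions $n\psi(\cdot/n)$ and $\psi(n\,\cdot)/n$, $n\in\mathbb N$.
\end{proof}

In particular, on a compact hyperbolic surface the series $\sum\psi(n)^2$ decides for every horocycle.

\section{Counterparts of the Theorems of Kurzweil and Tseng}\label{sec-KT}

Tseng \cite{Ts} extended Kurzweil's theorem by determining the rotations for which $\sum\psi(n)^\tau=\infty$ always implies full measure. For $\tau\ge2$, let $\Omega^{(\tau)}$ be the set of irrational $x$ for which there is a $c>0$ with
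\[
|x\wedge v|\ge c|v|^{-\tau}\qquad\text{for all }v\in V.
\]
Let $\Theta^{(\tau)}$ be the set of irrational $x$ for which $W(\psi)$ has full measure whenever $\sum n^{d-1}\psi(n)^{\tau d}=\infty$.

\begin{theorem}\label{thm-KT}
For every $\tau\ge2$ we have $\Omega^{(\tau)}=\Theta^{(\tau)}$.
\end{theorem}

The volume series $\sum n^{d-1}\psi(n)^{2d}$ dominates (\ref{series}). Hence the case $\tau=2$ says that it decides the measure of $W(\psi)$ for all $\psi$ exactly when $x\in\Omega^{(2)}$.

\subsection{The Case $x\in\Omega^{(\tau)}$.} Suppose that $W(\psi)$ does not have full measure, so that $\sum\Phi(T,\psi(T))<\infty$. Then $\psi\to0$, and the terms with $T=T_v$ show that $\psi(T_v)\le1/|v|$ for all but finitely many convergents. For large $T\in I_v$ we get
\[
\psi(T)^{\tau-1}\le|v|^{1-\tau}\ll|v||\eta_v|\ll\delta(T).
\]
The bound $\psi(T)^{\tau-1}\ll\delta(T)$ also holds for large thick $T$, and $\psi(T)^{\tau-1}\le\psi(T)$ for all large $T$. Therefore $T^d\psi(T)^{\tau d}\ll\Phi(T,\psi(T))$, and $\sum n^{d-1}\psi(n)^{\tau d}$ converges. This proves that $x\in\Theta^{(\tau)}$.

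\subsection{The Case $x\notin\Omega^{(\tau)}$.} Let $x$ be irrational and put $\varepsilon_i=2^{-i}$. Choose $v_i\in V$ of increasing length at least $1$, with $|v_i|^\tau|\eta_{v_i}|\le\varepsilon_i^{\tau+1}$. Set
\[
r_i=\varepsilon_i/|v_i|,\qquad N_i=r_i^{-\tau},\qquad N_0=0,
\]
and let $\psi=r_i$ on $(N_{i-1},N_i]$. Since $N_i\ge4N_{i-1}$, each block contributes $\gg1$ to $\sum n^{d-1}\psi(n)^{\tau d}$.

Now consider the contribution of the $i$th block to (\ref{series}). The terms with $n<|v_i|^2$ give $O((|v_i|r_i)^{2d})=O(\varepsilon_i^{2d})$. For the other terms, $n|\eta_{v_i}|\le N_i|\eta_{v_i}|\le\varepsilon_i$, and so $\delta(n)\le2|\eta_{v_i}||v_i|$. They give $O((N_ir_i|\eta_{v_i}||v_i|)^d)=O(\varepsilon_i^{2d})$. Thus (\ref{series}) converges and $x\notin\Theta^{(\tau)}$.\qed

\section{A Rate Valid for All Orbits}\label{sec-rate}

Kim \cite{Kim} proved that every irrational rotation approximates almost every target with error $o(1/n)$ along a subsequence. For lattice orbits, the rate that holds without any Diophantine hypothesis contains a logarithm.

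\begin{theorem}\label{thm-rate}
\begin{enumerate}
\item[(i)] For every lattice $\Gamma$, every irrational $x$ and almost all $y$,
\[
\liminf_{\|\gamma\|\to\infty}\|\gamma\|^{1/2}(\log\|\gamma\|)^{1/(2d)}\,|\gamma x-y|=0.
\]
\item[(ii)] Let $\Gamma=\SL_2(\Z)$, and let $\varphi$ be positive, non-decreasing and unbounded. There is an irrational $x$ such that, for almost all $y$,
\[
\lim_{\|\gamma\|\to\infty}\varphi(\|\gamma\|)\sqrt{\|\gamma\|\log\|\gamma\|}\;|\gamma x-y|=\infty.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Constant factors do not affect our series, so it suffices to consider one function $\psi$ in each part.

(i) Let $\psi(t)=t^{-1/2}(\log t)^{-1/(2d)}$ for large $t$. If $x\in\Omega^{(2)}$, apply Theorem \ref{thm-KT}. Otherwise there are arbitrarily long $v\in V$ with $N:=1/|\eta_v|\ge|v|^2$. If $N^{4/3}\le T\le\kappa^2N^2$, then $T\in I_v$ and $\delta(T)\gg T/N^2\ge T^{-1/2}$. Hence $\Phi(T,\psi(T))\gg1/\log N$. There are $\gg\log N$ such $T$, so the series diverges.

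(ii) Let $\psi(t)=1/(\varphi(t)\sqrt{t\log t})$ for large $t$. Choose the partial quotients of $\theta$ so that $q_{k+1}^{1/2}\ge2^kq_k$ and $\varphi(q_{k+1}^{1/2})\ge2^k$. Consider the $k$th inner sum of (\ref{series-mod}), with $k$ large. The terms with $n\le q_{k+1}^{1/2}$ contribute at most $2q_kq_{k+1}^{-1/2}\le2^{1-k}$. The others contribute at most
\[
4^{-k}\sum_{q_{k+1}^{1/2}<n<q_{k+1}^2}\frac1{n\log n}\ll4^{-k}.
\]
So (\ref{series-mod}) converges.
\end{proof}

\section{An Analogue for Hausdorff Measures}\label{sec-H}

A row of small balls may be covered more cheaply by larger balls. The same phenomenon occurs for rotations; see \cite{KRW}. The criterion for $\Hf$ therefore allows $\psi$ to be enlarged.

\begin{theorem}\label{thm-H}
Let $\Gamma$ be a lattice in $\SL_2(F)$, let $x$ be irrational, and let $f$ be a dimension function. If
\begin{equation}\label{series-H}
\sum_{T=1,2,4,\dots}T^df(\rho(T))\min\Big(1,\frac{\delta(T)}{\rho(T)}\Big)^d
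\end{equation}
converges for some non-increasing function $\rho\ge\psi$, then $\Hf(W(\psi))=0$. Otherwise $\Hf(W(\psi)\cap B)=\Hf(B)$ for every ball $B$.
\end{theorem}

If $r^{-d}f(r)$ is non-decreasing, then the summand is non-decreasing in $\rho(T)$, and only $\rho=\psi$ needs to be tested. For $\psi(t)=t^{-\alpha}$ with $\alpha>1/2$, the series with $f(r)=r^s$ and $\rho=\psi$ converges when $s>d/\alpha$. When $s=d/\alpha$, its thick terms are bounded below for every $\rho\ge\psi$. So for every dense orbit, $W(\psi)$ has Hausdorff dimension $d/\alpha$ and infinite measure in that dimension.

Let $\Hf_\infty$ denote Hausdorff content. We use the mass transference principle from balls to open sets. It extends results of Beresnevich and Velani \cite{BV} and of Koivusalo and Rams \cite{KR}; for this form see Zhong \cite{Zh}, Eriksson-Bique \cite{EB} and He \cite{He}.

\begin{lemma}\label{MTP}
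Let $B$ be a ball in $F^2$. Let $B_i$ be balls with radii tending to zero, such that almost every point of $B$ lies in infinitely many of them. Let $E_i\subset B_i$ be open sets with $\Hf_\infty(E_i)\ge c\mu(B_i)$ for a fixed $c>0$. Then $\Hf(B\cap\limsup E_i)=\Hf(B)$.
\end{lemma}

The first assertion of Theorem \ref{thm-H} is Lemma \ref{conv}, applied to $\rho$. For the second, we may assume that $r^{-2d}f(r)\to\infty$ as $r\to0$, since otherwise Theorem \ref{main} applies. We may also assume that $\psi\to0$, since otherwise $W(\psi)=F^2$.

Fix an annulus $K$. A \emph{ball of level $T$} is a ball $B(\gamma'x,\psi(T))$ with $\|\gamma'\|\le AT$. Here $A$ is a power of two, independent of $\psi$, which is fixed in the next proof. For $T\in I_v$ and $\psi(T)\le R\le\ell(T)$ put
\begin{equation}\label{content}
m(T,R)=\min_{\psi(T)\le s\le R}f(s)\bigg(\frac{\max(R,\delta(T))}{\max(s,\delta(T))}\bigg)^d\le f(R).
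\end{equation}

\begin{lemma}\label{row-measure}
Let $T,R$ be as above, and let $\gamma x\in K$ and $\|\gamma\|\le T$. There is a probability measure $\nu$, carried by a union of balls of level $T$ within distance $O(R)$ of $\gamma x$, such that
\[
\nu(B(y,s))\ll f(s)/m(T,R)\qquad\text{for all $y$ and all }s>0.
\]
If $R\ge\delta(T)/2$, these balls can be taken at distance at least $R$ from $\gamma x$.
\end{lemma}

\begin{proof}
Put $r=\psi(T)$ and $\delta=\delta(T)$. If $R<\delta/2$, then $m(T,R)=f(r)$, and we take normalized Lebesgue measure on $B(\gamma x,r)$.

Let $R\ge\delta/2$. By (\ref{row}), the points $\gamma P_{v,j}x$, $j\in\Lambda_v$, form a lattice in an affine $F$-line, with covering radius $\ll|\eta_v|H(T)\ll\delta$. For a suitable constant $C_1$, we can therefore choose $n\asymp(R/\max(r,\delta))^d$ of them that are $\max(r,\delta)$-separated and lie at distances between $2R$ and $C_1R$ from $\gamma x$. These satisfy
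\[
\|\gamma P_{v,j}\|\le\|\gamma\|+|j||\gamma v||v|\le T+C_1R|v|/|\eta_v|\le(1+C_1)T.
\]
So we fix $A\ge1+C_1$. Let $\nu$ be the average of the normalized Lebesgue measures on the balls of radius $r$ about the chosen points.

For $r\le s\le R$, we have $\nu(B(y,s))\ll(\max(s,\delta)/R)^d\ll f(s)/m(T,R)$. For $s>R$, use $m(T,R)\le f(s)$. For $s<r$,
\[
\nu(B(y,s))\ll\frac{(s/r)^{2d}}n\ll\frac{(s/r)^{2d}f(r)}{m(T,R)}\le\frac{f(s)}{m(T,R)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the second assertion of Theorem \ref{thm-H}]
Call a pair $(T,R)$ \emph{admissible} if the following holds. Whenever $\gamma x\in K$ and $\|\gamma\|\le T$, the ball $B(\gamma x,CR)$ contains a union $E$ of balls of level at least $T$ with $\Hf_\infty(E)\ge R^{2d}/C$. Here $C$ is a sufficiently large constant. Lower bounds for $\Hf_\infty$ will come from the mass distribution principle.

\emph{Step 1: a family $\mathcal A$ of admissible pairs.} We consider only large $T$, so that $f(\psi(T))>\psi(T)^{2d}$. For thick $T$, we put $(T,f(\psi(T))^{1/(2d)})$ into $\mathcal A$. The single ball $B(\gamma x,\psi(T))$ shows that this pair is admissible.

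Next, let $T\in I_v$ satisfy $\psi(T)\le L:=\min(\ell(T),1/|v|)$. The function $m(T,R)$ is continuous in $R$, and it exceeds $R^{2d}$ at $R=\psi(T)$. So one of three cases occurs.
\begin{enumerate}
\item[(a)] Some $R\in[\psi(T),L]$ satisfies $m(T,R)=R^{2d}$. We put one such pair $(T,R)$ into $\mathcal A$.
\item[(b)] There is no such $R$, and $L=1/|v|$. Then $m(T,L)>L^{2d}$, and we put $(T_v,1/|v|)$ into $\mathcal A$.
\item[(c)] There is no such $R$, and $L=\ell(T)<1/|v|$.
\end{enumerate}
The pairs in (a) and (b) are admissible by Lemma \ref{row-measure}.

If $I_v$ contains times of type (c), list them as $S_1<\dots<S_k$, and put $\ell_i=\ell(S_i)$ and $m_i=m(S_i,\ell_i)$. Then $\ell_i^{2d}<m_i\le f(\ell_i)$. Note that
\begin{equation}\label{early}
\delta(T)\le2|\eta_v||v|=2|v|^2\ell(T)/T\le2\ell(T)\qquad\text{if $T\in I_v$ and }\ell(T)\le1.
\end{equation}
As in the proof of Frostman's lemma, define
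\[
M_0=0,\qquad M_i=\min\big(f(\ell_i),\,M_{i-1}+m_i\big).
\]
Then $0\le M_i-M_{i-1}\le m_i$ and $M_k\ge m_k>\ell_k^{2d}$.

Let $\gamma x\in K$ and $\|\gamma\|\le T_v$. Let $\nu_i$ be the measure given by Lemma \ref{row-measure} for $(S_i,\ell_i)$. By (\ref{early}), it is carried by points at distances between $\ell_i$ and $O(\ell_i)$ from $\gamma x$. The measure $\sum_i(M_i-M_{i-1})\nu_i$ has total mass $M_k$, and it gives mass $O(f(s))$ to every ball of radius $s$. Indeed, the indices with $\ell_i\le2s$ contribute at most $f(2s)$ in total. Since $\ell_{i+1}\ge2\ell_i$, the ball meets the supports of only $O(1)$ other $\nu_i$, and each of these contributes $O(f(s))$. Thus $(T_v,M_k^{1/(2d)})$ is admissible, and we put it into $\mathcal A$.

Each $T$ occurs in at most three pairs of $\mathcal A$, and the radii tend to zero as $T\to\infty$.

\emph{Step 2: the sum of $\Phi(T,R)$ over $\mathcal A$ diverges.} Suppose that it converges. We construct a function $\rho\ge\psi$ for which (\ref{series-H}) converges, contrary to the hypothesis.

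The thick pairs give
\begin{equation}\label{thick-sum}
\sum_{T\ \mathrm{thick}}T^df(\psi(T))<\infty.
\end{equation}
In particular, $\psi(T_v)\le1/|v|$ for all but finitely many $v$. Since $\Phi(T_v,1/|v|)\gg1$, case (b) occurs for only finitely many $v$. So every large thin $T$ with $\psi(T)\le\ell(T)$ is of type (a) or (c).

We mark some of these times $S$ and assign to them a radius $\rho_S\in[\psi(S),\ell(S)]$. Every $S$ of type (a) is marked. If $(S,R)$ is its pair, let $\rho_S$ attain the minimum in (\ref{content}). Then $\Phi_f(S,\rho_S)=\Phi(S,R)$.

For the times of type (c) in $I_v$, let $i_0$ be the largest index with $M_{i_0}=f(\ell_{i_0})$, or $i_0=0$ if there is none. Then $M_k=M_{i_0}+\sum_{i>i_0}m_i$. If $i_0\geq1$, mark $S_{i_0}$ with the radius $\ell_{i_0}$. For $i>i_0$, mark $S_i$ with a radius that attains the minimum $m_i$. By (\ref{early}), the sum of $\Phi_f(S,\rho_S)$ over these marked times is at most
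\[
(2|v|^2)^dM_k\ll\Phi\big(T_v,M_k^{1/(2d)}\big).
\]
Altogether, $\sum_{S\ \mathrm{marked}}\Phi_f(S,\rho_S)<\infty$.

For marked $S\in I_v$ we have $\rho_S\le1/|v|$, so we may define
\[
\rho(t)=\max\big(\{\psi(t)\}\cup\{\rho_S:S\ge t\text{ marked}\}\big).
\]
This function is non-increasing. For marked $S\in I_v$ we have $S\ge|v|^2$ and $S\delta(S)/\rho_S\ge S\delta(S)/\ell(S)\gg|v|^2$. Hence $\Phi_f(T_v,\rho_S)\ll\Phi_f(S,\rho_S)$, and (\ref{geom}) gives
\[
\sum_{T\le S}\Phi_f(T,\rho_S)\ll\Phi_f(S,\rho_S).
\]
So the terms of (\ref{series-H}) in which $\rho(T)=\rho_S$ for some marked $S\ge T$ have a finite sum. They include all large $T$ of types (a) and (c), because $\psi(S_i)\le\ell_i\le\ell_{i_0}$ for $i\le i_0$.

For every other large $T$ we have $\rho(T)=\psi(T)$, and either $T$ is thick or $\ell(T)<\psi(T)$. The thick terms are covered by (\ref{thick-sum}). For the remaining $T\in I_v$, (\ref{early}) gives
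\[
\Phi_f(T,\psi(T))\le(2|v|^2)^df(\psi(T_v))\big(\ell(T)/\psi(T)\big)^d.
\]
The ratio $\ell(T)/\psi(T)$ is less than $1$ and at least doubles with $T$. So these terms sum to $O(T_v^df(\psi(T_v)))$ for each $v$, and (\ref{thick-sum}) applies again. Thus (\ref{series-H}) converges, which is the desired contradiction.

\emph{Step 3: mass transference.} Let $\tilde\psi(t)=\max\{R:(T,R)\in\mathcal A,\ T\ge t\}$. By Step 2 and Theorem \ref{main}, the set $W(\tilde\psi)$ has full measure. Hence almost every point of $K$ lies in infinitely many of the balls $B(\gamma x,CR)$ with $(T,R)\in\mathcal A$, $\gamma x\in K$ and $\|\gamma\|\le T$. By Lemma \ref{MTP}, the points that lie in balls of arbitrarily high level have full $\Hf$-measure in every ball inside $K$. Apart from the countable set $\Gamma x$, these points belong to $W(\psi(\cdot/A))$.

By (\ref{scale}), the hypothesis on $\psi$ also holds for $\psi(A\,\cdot)$. Applying the argument to this function gives the conclusion for $W(\psi)$ and every ball inside $K$. Every ball contains a smaller ball inside some annulus, and all balls have infinite $\Hf$-measure. This completes the proof.
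\end{proof}

\end{document}
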